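\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\opdiv}{div}

\begin{document}
\title[Supercritical problems without symmetry]{Infinitely many layered solutions of supercritical problems without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
\[
-\Delta u=|u|^{p-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\]
for $p\ge 2^*=\frac{2N}{N-2}$, in ring-shaped domains of $\R^N$ with no symmetry. We prove that a thin, but fixed, shell along an arbitrary closed hypersurface carries infinitely many solutions for all $p\ge2^*$ outside a set of Hausdorff dimension zero. The same is true in every strictly starshaped ring, once $p$ exceeds a threshold which depends on the ring. Any prescribed $p\geq 2^*$, for instance a higher critical exponent, is allowed if the thickness of the shell avoids a set of dimension zero. The solutions have any sufficiently large number of nodal domains, and their layers follow the level sets of an $m$-harmonic function, where $m=\frac{2p}{p-2}$.

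\textsc{Key words:} Supercritical elliptic problem; sign changing solutions; high frequency asymptotics; resonance.

\textsc{MSC2020:} 35J61, 35B33, 35B34.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded smooth domain in $\R^N$, $N\ge3$, and let $p>2$. This paper is about the Lane-Emden problem
\begin{equation}\label{P}
-\Delta u=|u|^{p-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}

Below the Sobolev exponent $2^*:=\frac{2N}{N-2}$, variational methods produce infinitely many solutions in any domain. From $2^*$ on, the shape of $\Omega$ matters. A strictly starshaped domain has no nontrivial solution, by Pohozhaev \cite{Po}, whereas an annulus has infinitely many radial ones for every $p$, by Kazdan and Warner \cite{KW}. For $p=2^*$, Bahri and Coron \cite{BC} obtained a positive solution whenever the reduced $\Z/2$-homology of $\Omega$ is nontrivial. Passaseo \cite{Pa1,Pa2} showed that their theorem fails from the higher critical exponents $2^*_{N,k}:=\frac{2(N-k)}{N-k-2}$ on, $1\le k\le N-3$. Most existence results for $p>2^*$ are of one of three kinds.

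In the first kind, $p$ is close to a critical exponent. Del Pino, Felmer and Musso \cite{DFM} treated $p$ slightly above $2^*$. Del Pino, Musso and Pacard \cite{DMP} found solutions concentrating along a boundary geodesic as $p\nearrow2^*_{N,1}$. Ackermann, Clapp and Pistoia \cite{ACP}, whose paper is our starting point, constructed positive and sign changing boundary layers as $p\nearrow 2^*_{N,k}$ in domains of revolution. See Deng, Mahmoudi and Musso \cite{DMM} for concentration along minimal submanifolds of the boundary.

In the second kind, a continuous group of symmetries lowers the dimension of the problem. We refer to Wei and Yan \cite{WY}, Clapp and Rizzi \cite{CR}, Cowan and Moameni \cite{CM}, the recent paper \cite{KMM} and the survey \cite{CP}. This approach can give infinitely many solutions.

In the third kind, $\Omega$ is close to a limit configuration. Domains with a small spherical hole were studied by del Pino and Wei \cite{DW} and by Dancer and Wei \cite{DaW}, and other singular perturbations by Molle and Passaseo \cite{MP}. The works closest to ours are those of Bartsch, Clapp, Grossi and Pacella \cite{BCGP} and Pacard, Pacella and Sciunzi \cite{PPS}, who found a positive solution in expanding annular domains and in thin tubes of nonresonant size, and that of Amadori, Gladiali and Grossi \cite{AGG}, who continued a given radial nodal solution to nearby domains. In these results the perturbation has to be small in terms of $p$ and of the solution which is sought. They yield finitely many solutions in any given domain.

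It is therefore natural to ask whether the theorem of Kazdan and Warner is only an effect of symmetry.

\begin{problem}\label{prob}
Are there domains without any symmetry in which \eqref{P} has infinitely many solutions throughout the supercritical range?
\end{problem}

We show that there are, up to a set of exponents of Hausdorff dimension zero. Neither the domain nor the exponent moves in our construction. The small parameter is the wavelength of the solution. Set
\[
\alpha:=\frac2{p-2},\qquad m:=2\alpha+2=\frac{2p}{p-2}.
\]
Thus $p\ge2^*$ corresponds to $2<m\le N$, and $p=2^*_{N,k}$ to $m=N-k$. Let $W=W_p$ be the solution of
\[
W''+|W|^{p-2}W=0\ \text{ in }\R,\qquad W(0)=W(1)=0,\qquad W>0\ \text{ in }(0,1).
\]
It is unique by scaling, it is odd, and $W(\theta+1)=-W(\theta)$.

A \emph{ring} is a bounded smooth domain whose boundary has two components $\Sigma_0,\Sigma_1$. Its \emph{$m$-potential} is the unique weak solution of
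\begin{equation}\label{pot}
\opdiv(|\nabla S|^{m-2}\nabla S)=0\ \text{ in }\Omega,\qquad S=0\ \text{ on }\Sigma_0,\qquad S=1\ \text{ on }\Sigma_1 .
\end{equation}
We call it \emph{regular} if it is smooth and has no critical point in $\overline\Omega$. We are interested in the following property of a ring $\Omega$ and an exponent $p$.

\begin{enumerate}
\item[$(L)$] The $m$-potential $S$ is regular and, for every large integer $\ell$, problem \eqref{P} has a solution $u_\ell\in C^2(\overline\Omega)$ with exactly $\ell$ nodal domains, such that
\[
u_\ell=\ell^{\alpha}\Bigl(|\nabla S|^{\alpha}\,W(\ell S)+O(1/\ell)\Bigr)\qquad\text{uniformly in }\Omega .
\]
\end{enumerate}
We say that a statement holds for \emph{nearly every} value of a real parameter if the set where it fails has Hausdorff dimension zero.

Let $\Sigma\subset\R^N$ be any smooth closed connected hypersurface, with unit normal $\nu$, and let $\rho\in C^\infty(\Sigma)$ be positive. Consider the shells
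\[
\Omega_\delta:=\{y+r\nu(y):y\in\Sigma,\ 0<r<\delta\rho(y)\}.
\]

\begin{theorem}\label{shell}
There is $\delta_0>0$, depending only on $\Sigma$ and $\rho$, such that
\begin{enumerate}
\item[(i)] for every $\delta\in(0,\delta_0)$, property $(L)$ holds in $\Omega_\delta$ for nearly every $p\in[2^*,\infty)$;
\item[(ii)] for every $p\in[2^*,\infty)$, property $(L)$ holds in $\Omega_\delta$ for nearly every $\delta\in(0,\delta_0)$.
\end{enumerate}
\end{theorem}

Part (i) is our answer to Problem \ref{prob}, and part (ii) includes the higher critical exponents themselves. The next result makes no smallness assumption on the domain.

\begin{theorem}\label{star}
Let $\Omega=D_1\setminus\overline{D_0}$, where $D_0\Subset D_1$ are bounded smooth domains, strictly starshaped with respect to the origin. More generally, let $\Omega$ be any ring whose harmonic potential is regular. Then there is $p_0=p_0(\Omega)$ such that $(L)$ holds for nearly every $p>p_0$.
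\end{theorem}

In particular, this applies to any smooth convex domain with a smooth convex hole, whatever the size and position of the hole. Near an annulus, thick rings are allowed for every exponent.

\begin{theorem}\label{annulus}
Given $0<t_1<t_2<1$, there is $\eta>0$ with the following property. If $\rho_0,\rho_1\in C^\infty(\mathbb S^{N-1})$ satisfy $\|\rho_i-1\|_{C^5}<\eta$ and $p\ge2^*$, then $(L)$ holds in
\[
\{ry:y\in\mathbb S^{N-1},\ t\rho_0(y)<r<\rho_1(y)\}
\]
for nearly every $t\in[t_1,t_2]$.
\end{theorem}

Our method leaves two questions open.

\begin{problem}
Are there infinitely many solutions also for the exceptional values of the parameters?
\end{problem}

\begin{problem}
Can one take $p_0=2^*$ in every strictly starshaped ring?
\end{problem}

The three theorems follow from one geometric criterion, Theorem \ref{main}. We construct approximate solutions of arbitrary order by the two-scale method that Whitham \cite{Wh} and Luke \cite{Lu} developed for nonlinear waves. Here the equation for the phase turns out to be \eqref{pot}. The difficulty is that eigenvalues of the linearized operator may come very close to zero. Following Malchiodi and Montenegro \cite{MM}, see also \cite{PPS}, we avoid these resonances by showing that small eigenvalues move monotonically with a parameter.

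Since the layers fill the whole domain, this takes two further steps. First, small eigenvalues could come from two different bands of a periodic operator. We exclude one of them by means of oscillating test functions, in the spirit of homogenization at a band edge \cite{AP}. Second, a rearrangement argument shows that the other band moves with $p$ at an explicit rate. This is what makes $\delta_0$ independent of $p$ in Theorem \ref{shell}(i).

In Section \ref{setting} we state the criterion, describe the approximate solution and prove the theorems. Appendix \ref{profile} is devoted to the profile $W$, Appendix \ref{error} to the error, Appendix \ref{small} to the small eigenvalues, and Appendix \ref{thin} to the potential of a thin shell.

\section{The geometric setting}\label{setting}

Let $\Omega$ be a ring with regular $m$-potential $S$. Parametrize $\Sigma_0$ by a closed connected manifold $\Sigma$ and set $M:=[0,1]\times\Sigma$. The flow of $\nabla S/|\nabla S|^2$ issuing from $\Sigma_0$ defines a diffeomorphism $F:M\to\overline\Omega$ with $S(F(s,y))=s$. In these coordinates the Euclidean metric is
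\begin{equation}\label{metric}
b^{-2}(ds^2+\gamma),\qquad b:=|\nabla S|,
\end{equation}
where $\gamma=\gamma(s,y)$ is a positive quadratic form on $T_y\Sigma$. It measures lengths along the level sets of $S$ in units of the local wavelength.

Let $I$ be a compact interval. A family $(\Omega_t,p_t)_{t\in I}$ of rings and exponents is \emph{admissible} if $t\mapsto p_t\in(2,\infty)$ is smooth and nondecreasing, the $m_t$-potential of $\Omega_t$ is regular for $m_t=2p_t/(p_t-2)$, and $F_t(s,y)$ is smooth on $I\times M$.

\begin{theorem}\label{main}
If an admissible family satisfies
\begin{equation}\label{T}
\frac{\partial}{\partial t}\Bigl[(p_t-1)^{1/4}\,\gamma_t(s,y)\Bigr]>0\qquad\text{on }I\times M
\end{equation}
in the sense of quadratic forms, then $(L)$ holds for nearly every $t\in I$.
\end{theorem}

Fix such a family and identify $\overline{\Omega_t}$ with $M$. We often drop the index $t$. The symbols $\Delta$, $\nabla$, $\opdiv$ and $dx$ refer to the metric \eqref{metric}. We also fix a metric on $\Sigma$, with measure $dy$, and write $dx=\omega\,ds\,dy$. The scalar product $\langle\cdot,\cdot\rangle$, the norms $|\cdot|_q$ of $L^q$ and the Sobolev norms are those of the product metric on $M$, so they do not depend on $t$.

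Set $\eps:=1/\ell$, where $\ell$ is a large integer, and
\[
f(u):=|u|^{p-2}u,\qquad Q:=f'(W),\qquad \|\psi\|_\eps^2:=|\psi|_2^2+\eps^2|d\psi|_2^2 .
\]
The function $u=\eps^{-\alpha}\tilde u$ solves \eqref{P} if and only if
\begin{equation}\label{Pe}
\eps^2\Delta \tilde u+f(\tilde u)=0\ \text{ in }M,\qquad \tilde u=0\ \text{ on }\partial M .
\end{equation}
Fix an integer $n\ge3$. Positive constants $c,C$ may depend on $n$, but not on $t$ or $\eps$, and $\eps$ is always assumed small.

\begin{proposition}\label{approx}
There is $v\in C^3(M)$, vanishing on $\partial M$, of the form
\begin{equation}\label{ansatz}
v=b^\alpha\,W(\Phi/\eps)\bigl(1+\eps^2A(\Phi/\eps)\bigr),\qquad \Phi=s+\eps^2\widetilde\Phi ,
\end{equation}
where $\widetilde\Phi$ and $A$ are smooth functions of $(\eps,t,x)\in[0,\eps_0]\times I\times M$, with values in $\R$ and in $C^2(\R/\Z)$ respectively, and $\widetilde\Phi=0$ on $\partial M$. It has the following properties, in which $L:=-\eps^2\Delta-f'(v)$.
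\begin{enumerate}
\item[(a)] $|\eps^2\Delta v+f(v)|_\infty\le C\eps^{n+1}$.
\item[(b)] If $\zeta\in C^\infty(M)$ and $\|\zeta\|_{H^j}\le\eps^{-2j/3}$ for $0\le j\le n+1$, there is $Z\in C^2(M)$, vanishing on $\partial M$, with
\[
|Z|_2\le C,\qquad |LZ+\eps^2\zeta\,W'(\Phi/\eps)|_2\le C\eps^{7/3}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
See Appendix \ref{error}.
\end{proof}

Next we straighten the layers, so that they do not move with $t$. Let
\[
T(s,y):=(\Phi(s,y),y),\qquad w:=b\sqrt\omega,\qquad \cT\phi:=(w\phi)\circ T^{-1}.
\]
The map $T$ is a diffeomorphism of $M$. It differs from the identity by $O(\eps^2)$, together with all its derivatives in $(t,s,y)$. Define a symmetric form $B_t$ on $H^1_0(M)$ by
\[
B_t(\cT\phi,\cT\varphi):=\int_M\bigl(\eps^2\nabla\phi\cdot\nabla\varphi-f'(v)\phi\varphi\bigr)\,dx .
\]
We have $f'(v)=b^2Q(\Phi/\eps)(1+\eps^2A(\Phi/\eps))^{p-2}$, and the change of variables turns $\Phi/\eps$ into $s/\eps$. Hence, by \eqref{metric},
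\begin{equation}\label{form}
B_t(\psi,\chi)=\int_M\Bigl(\eps^2\psi_s\chi_s-Q(s/\eps)\psi\chi+\eps^2\gamma^{-1}(d_y\psi,d_y\chi)\Bigr)ds\,dy+\eps\,\mathcal R_t(\psi,\chi).
\end{equation}
The last term collects the contributions of $A$, of $T-\mathrm{id}$ and of the derivatives of $w$. The form $B_t$ is of class $C^1$ in $t$, because $Q\in C(\R/\Z)$ depends smoothly on $p$ by Lemma \ref{cell}, and
\begin{equation}\label{rem}
|\mathcal R_t(\psi,\chi)|+|\partial_t\mathcal R_t(\psi,\chi)|\le C\|\psi\|_\eps\|\chi\|_\eps .
\end{equation}
Let $\mu_1(t)\le\mu_2(t)\le\cdots$ be the eigenvalues of $B_t$ with respect to $\langle\cdot,\cdot\rangle$.

\begin{proposition}\label{motion}
If $\psi$ is an eigenfunction of $B_t$ with $|\psi|_2=1$, and its eigenvalue satisfies $|\mu|\le\eps^3$, then $(\partial_tB_t)(\psi,\psi)\le-c$.
\end{proposition}

\begin{proof}
See Appendix \ref{small}.
\end{proof}

\begin{proposition}\label{invert}
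Let $a\ge4$. There is a set $\mathcal E_\ell\subset I$, which is a union of at most $C\ell^N$ intervals of length at most $C\ell^{-a}$, such that for $t\notin\mathcal E_\ell$ the Dirichlet problem for $L$ is uniquely solvable and
\[
|L^{-1}h|_\infty+\eps|\nabla L^{-1}h|_\infty\le C\eps^{-a-N/2}|h|_\infty\qquad\text{for all }h\in L^\infty(M).
\]
\end{proposition}

\begin{proof}
Let $\mathcal E_\ell$ be the set of $t$ such that $|\mu_j(t)|\le\eps^a$ for some $j$. Since $B_t(\psi,\psi)\ge c\eps^2|d\psi|_2^2-C|\psi|_2^2$, Weyl's law gives $\mu_j\ge c\eps^2j^{2/N}-C$. So only the indices $j\le C\ell^N$ contribute.

Each $\mu_j$ is continuous. Suppose that $|\mu_j(t)|\le\eps^3$, let $t_i\to t$, and let $\psi_i$ be normalized eigenfunctions for $\mu_j(t_i)$. A subsequence converges, weakly in $H^1_0$ and strongly in $L^2$, to a normalized eigenfunction $\psi$ for $\mu_j(t)$. From
\[
(\mu_j(t_i)-\mu_j(t))\langle\psi_i,\psi\rangle=(B_{t_i}-B_t)(\psi_i,\psi)
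\]
and Proposition \ref{motion} we see that all Dini derivatives of $\mu_j$ at $t$ are at most $-c$. Thus $\mu_j$ takes each value in $[-\eps^3,\eps^3]$ at most once, and $\{|\mu_j|\le\eps^a\}$ is an interval of length at most $2\eps^a/c$.

If $t\notin\mathcal E_\ell$, then $L$ is invertible and $\phi=L^{-1}h$ satisfies $|\phi|_2\le C\eps^{-a}|h|_2$. As $f'(v)$ is bounded, interior and boundary estimates on balls of radius $\eps$ give $|\phi|_\infty+\eps|\nabla\phi|_\infty\le C(\eps^{-N/2}|\phi|_2+|h|_\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $a\ge4$. Set $d:=a+N/2$ and $\beta:=\min\{1,\min_Ip_t-2\}$, and choose $n$ with $\beta(n-d)>d$. Let $t\notin\mathcal E_\ell$. The function $v+\phi$ solves \eqref{Pe} if
\[
\phi=L^{-1}\bigl[\eps^2\Delta v+f(v)+\mathcal N(\phi)\bigr],\qquad \mathcal N(\phi):=f(v+\phi)-f(v)-f'(v)\phi .
\]
Since $f'$ is $\beta$-H\"older continuous on bounded sets, $\mathcal N$ has Lipschitz constant at most $Cr^\beta$ on the ball of radius $r:=\eps^{n-d}$ in $C(M)$. Moreover $\eps^{-d}r^\beta\to0$ and $\eps^{-d}\eps^{n+1}=\eps r$. By Propositions \ref{approx}(a) and \ref{invert}, the right-hand side is a contraction of this ball. Its fixed point satisfies $|\phi|_\infty+\eps|\nabla\phi|_\infty\le r\le\eps$, and $u_\ell:=\eps^{-\alpha}(v+\phi)$ belongs to $C^2(\overline{\Omega})$ by elliptic regularity. The expansion in $(L)$ follows from \eqref{ansatz}.

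In the coordinates $\theta=\Phi/\eps\in[0,\ell]$ and $y$, the function $v+\phi$ and its $\theta$-derivative are uniformly close to $b^\alpha W(\theta)$ and $b^\alpha W'(\theta)$, and $v+\phi$ vanishes at $\theta=0$ and $\theta=\ell$. So for each $y$ it has exactly $\ell-1$ interior zeros, all of them simple. These zeros form $\ell-1$ disjoint graphs over $\Sigma$, and $u_\ell$ has exactly $\ell$ nodal domains.

Consequently $(L)$ can fail only at points which belong to infinitely many of the sets $\mathcal E_\ell$. Since $\sum_\ell\ell^{N-a\tau}<\infty$ for $\tau>(N+1)/a$, the set where $(L)$ fails has Hausdorff dimension at most $(N+1)/a$. This set does not depend on $a$, and $a$ is arbitrary.
\end{proof}

To produce admissible families we use the fact that regular potentials persist. The linearization of \eqref{pot} at a regular potential is
\begin{equation}\label{lin}
\sigma\mapsto\opdiv\bigl(b^{m-2}\nabla\sigma+(m-2)b^{m-4}(\nabla S\cdot\nabla\sigma)\nabla S\bigr).
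\end{equation}
It is uniformly elliptic, and invertible under Dirichlet conditions. Pull the equation back to a fixed domain and apply the implicit function theorem in $C^{4,1/2}$. We find that the potential remains regular under small changes of $m$ and $C^5$-small smooth deformations of the ring, and that it depends smoothly on them. The same argument in $C^{j,1/2}$, $j\geq4$, shows that in a smooth family the potential, and hence $F$, is jointly smooth in the point and the parameters. In the proofs below it suffices to treat compact intervals of parameters, because a countable union of sets of dimension zero has dimension zero.

\begin{proof}[Proof of Theorem \ref{star}]
In a strictly starshaped ring with $\Sigma_0=\partial D_0$ and harmonic potential $S$, the function $x\cdot\nabla S$ is harmonic, and it is positive on the boundary by Hopf's lemma. So $S$ is regular.

If the harmonic potential is regular, then the $m$-potential is regular for $m$ in an interval $[2,m_0]$, on which $-\Lambda\gamma\le\partial_m\gamma\le\Lambda\gamma$ for some constant $\Lambda$. Take $t=p$. Since $dm/dp=-4/(p-2)^2$, condition \eqref{T} holds as soon as $m\le m_0$ and
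\begin{equation}\label{threshold}
16\Lambda<\frac{(p-2)^2}{p-1}.
\end{equation}
Both inequalities are true for all large $p$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shell}]
By Lemma \ref{thinlemma}, the $m$-potential of $\Omega_\delta$ is regular for all $m\in[2,N]$ if $\delta$ is small. Moreover, $\hat\gamma:=\delta^2\gamma$ satisfies
\[
\hat\gamma\to\rho^{-2}g_\Sigma,\qquad\partial_m\hat\gamma\to0,\qquad\delta\,\partial_\delta\hat\gamma\to0\qquad\text{as }\delta\to0,
\]
uniformly on $[2,N]\times M$, where $g_\Sigma$ is the induced metric. So the constant $\Lambda$ of the previous proof, now for $m\in[2,N]$, can be taken to tend to zero with $\delta$. The right-hand side of \eqref{threshold} increases with $p$. Hence, for small $\delta$, \eqref{threshold} holds for all $p\ge2^*$. This proves (i).

For (ii) we keep $p$ fixed and take $t=-\log\delta$. Then $\partial_t\gamma=\delta^{-2}(2\hat\gamma-\delta\,\partial_\delta\hat\gamma)$, which is positive for small $\delta$, uniformly in $m\in[2,N]$.
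\end{proof}

\begin{proof}[Proof of Theorem \ref{annulus}]
In the annulus $t<r<1$ the $m$-potential is radial, and $S'(r)$ is proportional to $r^{-1-q}$, where $q:=\frac{N-m}{m-1}$. Integration gives
\[
\gamma=(rS')^2g_{\mathbb S^{N-1}},\qquad rS'=\Bigl(\int_t^1\tau^{-1-q}\,d\tau\Bigr)^{-1}+q(1-s).
\]
Thus $\partial_t\gamma>0$. By persistence, and by compactness of $[t_1,t_2]\times[2,N]$, this inequality and the regularity of the potential survive if $\eta$ is small. We apply Theorem \ref{main} with $p_t$ constant.
\end{proof}

\begin{remark}
Proposition \ref{approx} only needs a regular potential. Thinness, closeness to an annulus and largeness of $p$ serve to guarantee this regularity and to verify \eqref{T}, which can also be checked in other ways. For example, let $\mathrm{II}$ be the second fundamental form of the level sets of a regular $m$-potential, that is, the tangential derivative of $\nabla S/|\nabla S|$, and let $h$ be their metric. Equation \eqref{pot} gives
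\[
\partial_s\gamma=2b\Bigl(\mathrm{II}-\frac{\operatorname{tr}\mathrm{II}}{m-1}\,h\Bigr).
\]
Suppose that every principal curvature is smaller than $\operatorname{tr}\mathrm{II}/(m-1)$, and let $0<d<1$. Then Theorem \ref{main}, with $t=-s_0$, yields $(L)$ in the slab $\{s_0<S<s_0+d\}$ for nearly every $s_0\in[0,1-d]$.
\end{remark}

\appendix

\section{Estimates of the periodic profile}\label{profile}

Let $\cH:=-\frac{d^2}{d\theta^2}-Q$. The potential $Q=(p-1)|W|^{p-2}$ is continuous, even, $1$-periodic and decreasing on $[\frac12,1]$. For $|\kappa|\le\pi$, let $L^2_\kappa$ be the space of functions with $e(\theta+1)=-\exp(i\kappa)e(\theta)$, normed by $L^2(0,1)$. Thus $\kappa=0$ is the antiperiodic case. Let $E_1(\kappa)\le E_2(\kappa)\le\cdots$ be the eigenvalues of $\cH$ in $L^2_\kappa$, with orthonormal eigenfunctions $e_{j,\kappa}$.

\begin{lemma}\label{bands}
Locally uniformly in $p>2$, there is $c_0>0$ such that
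\[
E_1(\kappa)\le-c_0,\qquad E_2(\kappa)\ge c_0\kappa^2,\qquad E_3(\kappa)\ge c_0 .
\]
The kernel of $\cH$ in $L^2_0$ is spanned by $W'$. For small $\kappa$ and a suitable choice of phase,
\begin{equation}\label{edge}
e_{2,\kappa}=\exp(i\kappa\theta)\,W'/\|W'\|_{L^2(0,1)}+O(\kappa)\qquad\text{in }L^2_\kappa .
\end{equation}
\end{lemma}

\begin{proof}
We use the following facts on Hill's equation \cite[Chapters 2 and 3]{Ea}. One has $E_1(\kappa)\le E_1(0)\le E_2(0)\le E_2(\kappa)\le E_2(\pi)\le E_3(\kappa)$ and $E_2(0)<E_2(\pi)$. An antiperiodic eigenfunction with exactly one zero in $[0,1)$ belongs to $E_1(0)$ or to $E_2(0)$. Finally, the discriminant $D$ is an entire function, and $D(E_j(\kappa))=-2\cos\kappa$.

Now $\cH W'=0$, and $W'$ has exactly one zero in $[0,1)$. Also $\int_0^1W\,\cH W=-(p-2)\int_0^1W^p<0$. Hence $E_1(0)<0=E_2(0)$. This gives the bounds for $E_1$ and $E_3$, and identifies the kernel. The bound for $E_2$ follows from
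\[
2(1-\cos\kappa)=D(E_2(\kappa))-D(0)\le CE_2(\kappa).
\]
Formula \eqref{edge} is the perturbation of a simple eigenvalue for the family $\exp(-i\kappa\theta)\cH\exp(i\kappa\theta)$ in $L_0^2$. The constants are locally uniform because $Q$ depends continuously on $p$.
\end{proof}

The nonlinearity is not smooth at zero. We get around this by fixing the zeros of the profile. Let $Y$ be the Banach space of real antiperiodic $C^1$ functions, and let $X$ be that of real antiperiodic $C^3$ functions which vanish at $0$. Division by $\sin\pi\theta$ is a bounded map from $X$ to $C^2(\R/\Z)$. Let $X^+$ be the open set where the quotient is positive. It contains $W$.

\begin{lemma}\label{cell}
The map $(p,U)\mapsto f(U)$ is smooth from $(2,\infty)\times X^+$ to $Y$. The map $(U,\lambda)\mapsto\cH U+\lambda W'$ is an isomorphism from $X\times\R$ onto $Y$. The functions $W\in X$ and $Q\in C(\R/\Z)$ depend smoothly on $p$.
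\end{lemma}

\begin{proof}
For $p>2$ the map $p\mapsto|\sin\pi\theta|^{p-2}$ is smooth into $C(\R/\Z)$, so $p\mapsto f(\sin\pi\theta)$ is smooth into $Y$. The first claim follows from $f(U)=f(\sin\pi\theta)(U/\sin\pi\theta)^{p-1}$.

Given $h\in Y$, there is exactly one $\lambda$ with $h-\lambda W'\perp W'$. Since $W'(0)\ne0$, there is then exactly one antiperiodic $U\in C^2$ with $\cH U=h-\lambda W'$ and $U(0)=0$. As $QU=(p-1)f(W)\,U/W$ is of class $C^1$, we get $U\in X$.

Near any $\bar p>2$, the implicit function theorem now gives a smooth curve $(U_p,\lambda_p)$ in $X^+\times\R$ through $(W_{\bar p},0)$, with $U_p''+f(U_p)=\lambda_pW'_{\bar p}$. Multiplying by $U_p'$ and integrating over $(0,1)$ we obtain $\lambda_p=0$. So $U_p=W_p$. Finally, $Q=(p-1)|\sin\pi\theta|^{p-2}(W/\sin\pi\theta)^{p-2}$.
\end{proof}

The next lemma accounts for the factor $(p-1)^{1/4}$ in \eqref{T}.

\begin{lemma}\label{mono}
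For all $p>2$ and $|\kappa|\le\pi$,
\[
\int_0^1\Bigl(\partial_pQ-\frac{Q}{4(p-1)}\Bigr)|e_{1,\kappa}|^2\,d\theta\ge0 .
\]
\end{lemma}

\begin{proof}
We first show that on $[0,1]$ the modulus $r:=|e_{1,\kappa}|$ is a nonincreasing function of $|\theta-\frac12|$. The eigenvalue $E_1(\kappa)$ is simple for every $\kappa$, so by continuity we may assume $0<|\kappa|<\pi$. Then $e_{1,\kappa}$ and its conjugate are independent solutions of the same equation, so $r>0$. Write $e_{1,\kappa}=r\exp(i\vartheta)$ and $\Theta:=\vartheta(1)-\vartheta(0)$. By the Cauchy-Schwarz inequality,
\[
E_1(\kappa)=\int_0^1(r'^2+r^2\vartheta'^2-Qr^2)\ge\int_0^1(r'^2-Qr^2)+\Theta^2\Bigl(\int_0^1r^{-2}\Bigr)^{-1}.
\]
Let $r_*$ be the symmetric decreasing rearrangement of $r$ about $\frac12$ on $\R/\Z$. By the P\'olya-Szeg\H{o} and Hardy-Littlewood inequalities, replacing $r$ by $r_*$ does not increase the right-hand side. The new value is the energy of the unit vector $r_*\exp(i\vartheta_*)\in L^2_\kappa$, where $\vartheta_*'=\Theta r_*^{-2}/\int_0^1r_*^{-2}$. This vector is therefore a first eigenfunction, and $r=r_*$.

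It follows that $r^2$ is a positive superposition of indicator functions of intervals centered at $\frac12$. So it suffices to prove that $(p-1)^{-1/4}\int_{1/2}^{1/2+\tau}Q$ is nondecreasing in $p$ for each $\tau\in(0,\frac12]$.

Use the first integral $W'^2=\frac2p(W(\frac12)^p-W^p)$ and the variable $z=(W/W(\frac12))^p$. With $\mathrm B(x):=\int_0^1z^{x-1}(1-z)^{-1/2}dz$ we find $W(\frac12)^{p-2}=\frac2p\mathrm B(\frac1p)^2$ and
\[
\int_{1/2}^{1/2+\tau}Q=G(p,z_0):=(p-1)\,\frac{\mathrm B(1/p)}p\int_{z_0}^1\frac{z^{-1/p}\,dz}{\sqrt{1-z}},
\]
where $z_0\in[0,1)$ is determined by
\[
2\tau=\frac1{\mathrm B(1/p)}\int_{z_0}^1\frac{z^{1/p-1}\,dz}{\sqrt{1-z}} .
\]
For any positive weight, the mean of $\log z$ over $(z_0,1)$ is at least its mean over $(0,1)$. Hence the last right-hand side is nonincreasing in $p$ for fixed $z_0$. So $z_0$ is nonincreasing in $p$ for fixed $\tau$. As $G$ decreases with $z_0$, it remains to estimate $\partial_p\log G$ for fixed $z_0$.

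The function $g:=-\mathrm B'/\mathrm B$ is decreasing, $g(\frac12)=2\log2$, and $x\mathrm B(x)=\pi/\mathrm B(x+\frac12)$. Using again the remark on the mean of $\log z$, and then $p^2\ge4(p-1)$, we obtain
\[
\partial_p\log G\ge\frac1{p-1}-\frac{g(\frac12+\frac1p)+g(1-\frac1p)}{p^2}
\ge\frac1{p-1}-\frac{4\log2}{p^2}\ge\frac{1-\log2}{p-1}.
\]
Since $1-\log2>\frac14$, the proof is complete.
\end{proof}

\section{The size of the error}\label{error}

We prove Proposition \ref{approx}. The profile is first constructed for an arbitrary phase $\Phi$ without critical points, because part (b) will come from varying the phase. A \emph{local expression of order $j$} is a smooth function of $t$, of $x\in M$ and of the derivatives of $\Phi$ at $x$ up to order $j$, defined where $d\Phi\neq0$.

\subsection*{The profile}
Let $U:M\to X^+$ be smooth. Primes denote derivatives in $\theta$, while $\nabla$ and $\Delta$ act on $x$ with $\theta$ fixed. If $v(x):=U(x)(\Phi(x)/\eps)$, then $\eps^2\Delta v+f(v)$ is the value at $\theta=\Phi/\eps$ of
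\begin{equation}\label{two}
|\nabla\Phi|^2U''+f(U)+\eps\bigl(2\nabla\Phi\cdot\nabla U'+\Delta\Phi\,U'\bigr)+\eps^2\Delta U .
\end{equation}
We look for $U=\sum_{j=0}^n\eps^jU_j$ and $\lambda=\sum_{j=1}^n\eps^j\lambda_j$ such that \eqref{two} equals $\lambda W'$ up to order $\eps^n$. By Lemma \ref{cell} we may expand $f(U)$ in $Y$ by Taylor's formula. The term of order zero vanishes for $U_0:=|\nabla\Phi|^\alpha W$. Since $f'(U_0)=|\nabla\Phi|^2Q$, the equation of order $j\ge1$ is
\[
|\nabla\Phi|^2\cH U_j+\lambda_jW'=2\nabla\Phi\cdot\nabla U_{j-1}'+\Delta\Phi\,U_{j-1}'+\Delta U_{j-2}+N_j .
\]
Here $U_{-1}=0$, $N_1=0$, and $N_j\in Y$ is a smooth function of $p,U_0,\dots,U_{j-1}$. By Lemma \ref{cell} and induction, this determines $U_j\in X$ and $\lambda_j\in\R$ as local expressions of order $j+1$.

For $j=1$ the right-hand side is a multiple of $W'$. Hence $U_1=0$ and
\[
\lambda_1[\Phi]=2\nabla\Phi\cdot\nabla|\nabla\Phi|^\alpha+|\nabla\Phi|^\alpha\Delta\Phi=|\nabla\Phi|^{-\alpha}\opdiv\bigl(|\nabla\Phi|^{m-2}\nabla\Phi\bigr).
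\]
For $j=2$ it is a multiple of $W$, which is orthogonal to $W'$. Hence $\lambda_2=0$.

Thus, for smooth $\Phi$ close to $s$ in $C^{n+3}$ and for small $\eps$, the function $v[\Phi]:=U[\Phi](\Phi/\eps)$ satisfies
\begin{equation}\label{identity}
\eps^2\Delta v[\Phi]+f(v[\Phi])=\lambda[\Phi]\,W'(\Phi/\eps)+\eps^{n+1}R[\Phi](\Phi/\eps).
\end{equation}
The remainder $R$ is a $Y$-valued local expression of order $n+3$, which is also smooth in $\eps\in[0,\eps_0]$. If $\Phi=s$ on $\partial M$, then $\Phi/\eps$ is an integer there, so $v[\Phi]=0$ on $\partial M$.

\subsection*{The phase}
By \eqref{pot} we have $\lambda_1[s]=0$. The linearization $\cL$ of $\lambda_1$ at $s$ is $b^{-\alpha}$ times the operator \eqref{lin}, so it is invertible under Dirichlet conditions. Put $\Phi=s+\sum_{j=2}^{n-1}\eps^j\Phi_j$. In the expansion of $\lambda[\Phi]$ the coefficients of $\eps$ and $\eps^2$ vanish. For $2\le j\le n-1$, the coefficient of $\eps^{j+1}$ is $\cL\Phi_j$ plus a smooth function determined by $\Phi_2,\dots,\Phi_{j-1}$. We choose the $\Phi_j$ successively, with $\Phi_j=0$ on $\partial M$, so that these coefficients vanish. They are smooth on $I\times M$, and $\lambda[\Phi]=O(\eps^{n+1})$.

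The function $v:=v[\Phi]$ has the form \eqref{ansatz}, because $U[\Phi]-b^\alpha W$ is $\eps^2$ times a smooth $X$-valued function. Part (a) follows from \eqref{identity}.

\subsection*{The test functions}
Given $\zeta$ as in (b), solve $\cL\sigma=\zeta$ with $\sigma=0$ on $\partial M$. Then
\begin{equation}\label{sigma}
\|\sigma\|_{H^{j+2}}\le C\eps^{-2j/3},\qquad0\le j\le n+1 .
\end{equation}
Let $D_\sigma$ denote the derivative of a local expression at $\Phi$ in the direction $\sigma$. For an expression of order $j$, its norm at $x$ is at most $C\sum_{i\le j}|\nabla^i\sigma(x)|$. Define
\[
Z:=\frac{d}{d\eta}\Big|_{\eta=0}v[\Phi+\eta\eps\sigma]=\bigl(\sigma U'+\eps D_\sigma U\bigr)(\Phi/\eps).
\]
Then $Z\in C^2(M)$ and $Z=0$ on $\partial M$. By \eqref{sigma},
\[
|Z|_2\le C|\sigma|_2+C\sum_{j=0}^n\eps^{j+1}\|\sigma\|_{H^{j+1}}\le C.
\]
Since $U$ is of class $C^3$ and $R$ is of class $C^1$ in $\theta$, we may differentiate \eqref{identity}. This gives, at $\theta=\Phi/\eps$,
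\[
-LZ=\eps\,(D_\sigma\lambda)\,W'+\sigma\lambda W''+\eps^{n+1}\bigl(\sigma R'+\eps D_\sigma R\bigr).
\]
The terms $\sigma\lambda W''$ and $\eps^{n+1}\sigma R'$ are $O(\eps^{n+1})$ in $L^2$. The last term is bounded in $L^2$ by $C\eps^{n+2}\|\sigma\|_{H^{n+3}}\le C\eps^{(n+4)/3}$. Finally,
\[
|\eps D_\sigma\lambda-\eps^2\zeta|_2\le C\eps^4\|\sigma\|_{H^2}+C\sum_{j=3}^n\eps^{j+1}\|\sigma\|_{H^{j+1}}\le C\eps^{8/3}.
\]
As $n\ge3$, this proves (b). \qed

\section{An estimate of the small eigenvalues}\label{small}

We prove Proposition \ref{motion}. Let $\psi$ be a real eigenfunction as in its statement. By \eqref{form} and \eqref{rem}, $\|\psi\|_\eps\le C$.

Consider $\cH_\eps:=-\eps^2\partial_s^2-Q(s/\eps)$ on $(0,1)$, with Dirichlet conditions. By odd reflection, this is the restriction to odd functions of the same operator on $\R/2\Z$. There, the functions
\begin{equation}\label{basis}
e_{j,\kappa}(s/\eps),\qquad j\ge1,\quad\kappa\in\pi\eps\Z\cap(-\pi,\pi],
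\end{equation}
form an orthogonal basis of eigenfunctions, all of norm $\sqrt2$. By Lemma \ref{bands}, the spectrum of $\cH_\eps$ lies in $[-\max Q,-c_0]\cup[0,\infty)$. Let $P$ be the spectral projection onto the negative part, which corresponds to $j=1$. We let it act in the variable $s$ and set
\[
\psi_-:=P\psi,\qquad\psi_+:=\psi-\psi_- .
\]
The projection $P$ commutes with $d_y$, and $\eps^2|\partial_s\psi_-|_2^2\le C|\psi_-|_2^2$. Hence $\psi_\pm\in H^1_0(M)$ and $\|\psi_\pm\|_\eps\le C$.

\begin{lemma}\label{low}
One has $\langle\cH_\eps\psi_+,\psi_+\rangle+\eps^2|d_y\psi_+|_2^2\le C\eps$.
\end{lemma}

\begin{proof}
If $g$ is a smooth function of $s$, then $[g,\cH_\eps]=2\eps^2g'\partial_s+\eps^2g''$. Write $P$ as the integral of $(z-\cH_\eps)^{-1}$ over a fixed contour which surrounds $[-\max Q,-c_0]$ and avoids $[0,\infty)$. On this contour $(z-\cH_\eps)^{-1}$ and $\eps\partial_s(z-\cH_\eps)^{-1}$ are uniformly bounded in $L^2$. From
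\[
[g,(z-\cH_\eps)^{-1}]=(z-\cH_\eps)^{-1}[g,\cH_\eps](z-\cH_\eps)^{-1}
\]
we get $\|(1-P)gP\|\le\|[g,P]\|\le C\eps\|g\|_{C^2}$. Applying this, for each $y$, to the entries of $\gamma^{-1}(\cdot,y)$ we obtain
\[
\Bigl|\eps^2\int_M\gamma^{-1}(d_y\psi_-,d_y\psi_+)\,ds\,dy\Bigr|\le C\eps\|\psi\|_\eps^2\le C\eps .
\]
The claim now follows from $B_t(\psi,\psi_+)=\mu|\psi_+|_2^2$, together with \eqref{form} and \eqref{rem}.
\end{proof}

The second band touches zero, so this lemma alone does not make $\psi_+$ small. It says that $\psi_+$ is close to a slow modulation of $W'(s/\eps)$, which is a displacement of the layers. Such displacements are controlled by the invertible operator $\cL$.

\begin{lemma}\label{plus}
One has $|\psi_+|_2^2\le C\eps^{1/6}$.
\end{lemma}

\begin{proof}
Let $(Y_h)$ be an orthonormal basis of eigenfunctions of the fixed Laplacian on $\Sigma$, with eigenvalues $\nu_h\ge0$. Expand the odd extension of $\psi_+$ as $\sum_{j\ge2,\kappa,h}a_{j\kappa h}\,e_{j,\kappa}(s/\eps)Y_h(y)$. By Lemma \ref{low},
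\[
\sum\bigl(E_j(\kappa)+\eps^2\nu_h\bigr)|a_{j\kappa h}|^2\le C\eps .
\]
Keep only the terms with $j=2$, $|\kappa|\le\eps^{1/3}$ and $\eps^2\nu_h\le\eps^{2/3}$. By Lemma \ref{bands}, the sum of the other terms has norm $O(\eps^{1/6})$. In the terms we keep, substitute \eqref{edge}. The resulting errors are orthogonal for distinct pairs $(\kappa,h)$, so their sum has norm $O(\eps^{1/3})$. Taking real parts we get
\begin{equation}\label{modul}
|\psi_+-\tilde\zeta\,W'(s/\eps)|_2\le C\eps^{1/6},
\end{equation}
where $\tilde\zeta$ is the real part of a combination of the functions $\exp(i\kappa s/\eps)Y_h(y)$ with $|\kappa|/\eps\le\eps^{-2/3}$ and $\sqrt{\nu_h}\le\eps^{-2/3}$. Its coefficients are bounded in $\ell^2$. Hence $\|\tilde\zeta\|_{H^j}\le C\eps^{-2j/3}$ for $0\le j\le n+1$.

The function $\zeta:=(\tilde\zeta\circ T)\,w\,\Phi_s/\omega$ satisfies the same bounds. With $\phi:=\cT^{-1}\psi$, a change of variables gives
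\[
\langle\psi,\tilde\zeta\,W'(s/\eps)\rangle=\int_M\phi\,\zeta\,W'(\Phi/\eps)\,dx .
\]
By linearity, Proposition \ref{approx}(b) provides a function $Z$ for this $\zeta$. Then
\[
\mu\langle\psi,\cT Z\rangle=B_t(\psi,\cT Z)=\int_M\phi\,LZ\,dx=-\eps^2\langle\psi,\tilde\zeta\,W'(s/\eps)\rangle+O(\eps^{7/3}).
\]
The left-hand side is $O(\eps^3)$, so $\langle\psi,\tilde\zeta\,W'(s/\eps)\rangle=O(\eps^{1/3})$. By \eqref{modul} we conclude that $|\psi_+|_2^2=\langle\psi,\psi_+\rangle=O(\eps^{1/6})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{motion}]
Below, $Q$ is evaluated at $s/\eps$, integrals are taken with respect to $ds\,dy$, and $o(1)$ is uniform in $t$ and $\psi$. Set $K:=\eps^2\int_M\gamma^{-1}(d_y\psi,d_y\psi)$. From $B_t(\psi,\psi)=\mu$ we get $K=-\langle\cH_\eps\psi,\psi\rangle+O(\eps)$. Together with Lemmas \ref{low} and \ref{plus}, this yields
\begin{equation}\label{K}
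\int_MQ\psi^2\ge K-C\eps,\qquad K\ge c_0|\psi_-|_2^2-C\eps\ge\frac{c_0}2 .
\end{equation}

For each $y$, the odd extension of $\psi_-$ is a combination of the functions \eqref{basis} with $j=1$. The function $\partial_pQ-\frac Q{4(p-1)}$ is even and $1$-periodic in $\theta$, so multiplication by it does not couple different values of $\kappa$. By Lemma \ref{mono}, its integral against $\psi_-^2$ is nonnegative. Lemma \ref{plus} and \eqref{K} then give
\begin{equation}\label{dQ}
\int_M\partial_pQ\,\psi^2\ge\frac{K}{4(p-1)}-o(1).
\end{equation}

Write $\dot p:=dp_t/dt\ge0$. By \eqref{T} and compactness, there is $c_1>0$ such that
\[
\partial_t(\gamma^{-1})\le\Bigl(\frac{\dot p}{4(p-1)}-c_1\Bigr)\gamma^{-1}.
\]
We differentiate \eqref{form} and use \eqref{rem} and \eqref{dQ} to obtain
\[
(\partial_tB_t)(\psi,\psi)\le-\dot p\int_M\partial_pQ\,\psi^2+\Bigl(\frac{\dot p}{4(p-1)}-c_1\Bigr)K+C\eps\le-c_1K+o(1).
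\]
By \eqref{K}, this is at most $-c_0c_1/4$ for small $\eps$.
\end{proof}

\section{The potential of a thin shell}\label{thin}

\begin{lemma}\label{thinlemma}
There is $\delta_1>0$ such that the $m$-potential of $\Omega_\delta$, with $\Sigma_0=\Sigma$, is regular for $0<\delta\le\delta_1$ and $2\le m\le N$. The map $(\delta,m)\mapsto\delta^2\gamma$, with values in the continuous tensor fields on $M$, extends to a $C^1$ map on $[0,\delta_1]\times[2,N]$. For $\delta=0$ it equals $\rho^{-2}g_\Sigma$.
\end{lemma}

\begin{proof}
Parametrize $\overline{\Omega_\delta}$ by $(z,y)\mapsto y+\delta z\rho(y)\nu(y)$, $(z,y)\in M$. Let $g_r$ be the metric of the parallel hypersurface at distance $r$. The Euclidean metric becomes $\delta^2(\rho\,dz+z\,d\rho)^2+g_{\delta z\rho}$, and
\[
\delta^2|\nabla S|^2=\rho^{-2}S_z^2+\delta^2\bigl|d_yS-zS_z\,d\log\rho\bigr|^2_{g_{\delta z\rho}} .
\]
After multiplication by $(\delta\rho)^m$, equation \eqref{pot} reads $\mathcal F(\delta,m,S)=0$. The coefficients of the quasilinear operator $\mathcal F$ are smooth up to $\delta=0$ as long as $S_z>0$, and $\mathcal F(0,m,S)=\partial_z(S_z^{m-1})$.

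The linearization at $\delta=0$, $S=z$ is $(m-1)\partial_z^2$. By integrating in $z$ we therefore find, for any $k$, smooth functions $S_1,\dots,S_k$ of $(m,z,y)$ which vanish at $z=0,1$, such that for $\bar S:=z+\sum_{i=1}^k\delta^iS_i$ the error $\mathcal F(\delta,m,\bar S)$ is $\delta^{k+1}$ times a smooth function.

Fix an integer $j>N/2+2$. Near $S=z$, the map $\mathcal F$ is smooth from $H^{j+2}$ to $H^j$, with bounds independent of $\delta$ and $m$. Up to a smooth positive factor, its linearization at $\bar S$ is an operator in divergence form without lower order terms. The coefficients are uniformly smooth, and the ellipticity constant is at least $c\delta^2$. The energy estimate and the usual proof of elliptic regularity by difference quotients bound the inverse, from $H^j$ to $H^{j+2}\cap H^1_0$, by $C\delta^{-d}$. Here $d\ge1$ depends only on $j$.

Take $k>2d+1$. The contraction principle gives an exact solution $S=\bar S+r$ with $\|r\|_{H^{j+2}}\le C\delta^{k+1-d}$, at which the inverse of the linearization obeys the same bound. Differentiating the equation for $r$ we get
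\[
\|\partial_\delta r\|_{H^{j+2}}+\|\partial_mr\|_{H^{j+2}}\le C\delta^{-d}\bigl(\delta^k+\|r\|_{H^{j+2}}\bigr)\le C\delta^{k+1-2d}.
\]
Hence $(\delta,m)\mapsto S\in C^4(M)$ is of class $C^1$ up to $\delta=0$, where $S=z$. In particular $S_z>0$. For $\delta>0$ the function $S$ is then smooth by elliptic regularity, so the potential is regular.

It follows that $\delta^2|\nabla S|^2$ and the vector field $\nabla S/|\nabla S|^2$ are $C^1$ functions of $(\delta,m)$ with values in $C^3$. For $\delta=0$ they equal $\rho^{-2}$ and $\partial_z$. So the flow of this field, together with its derivative in $y$, is $C^1$ in $(\delta,m)$, and for $\delta=0$ it gives the identity of $M$. By \eqref{metric}, $\delta^2\gamma$ is $\delta^2|\nabla S|^2$ times the tangential part of the Euclidean metric, pulled back by the flow. This proves the lemma.
\end{proof}

\end{document}
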